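\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The range of the Calder\'on problem]{The range of the Calder\'on problem and perfect cloaking with uniformly elliptic conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}

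\begin{abstract}
We determine which operators are Dirichlet-to-Neumann maps of bounded, uniformly elliptic, matrix-valued conductivities that equal the identity near the boundary, in dimensions three and higher. On an analytic domain the only conditions are the evident ones: symmetry, conservation of current, analyticity and the strong maximum principle. In particular, data corrupted by a small analytic error which respects the first two conditions are the exact data of another medium. We also construct a perfect cloak which is uniformly elliptic: whatever conductor it encloses, the measurements are exactly those of the homogeneous medium.
\end{abstract}

\maketitle

\section{Introduction}

The inverse problem published by Calder\'on in 1980 \cite{Cal} can be set as follows. Let $D\subset\R^d$ be a bounded domain, whose boundary we assume smooth and connected. By a \emph{conductivity} we mean a measurable field $\gamma$ of real symmetric positive definite matrices such that $\gamma$ and $\gamma^{-1}$ are bounded. Its Dirichlet-to-Neumann map (DN map) is the symmetric operator $\Lambda_\gamma:H^{1/2}(\partial D)\to H^{-1/2}(\partial D)$ given by
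\[
\ip{\Lambda_\gamma f}{f}=\min\Big\{\int_D\gamma\nabla u\cdot\nabla u:\ u\in H^1(D),\ u|_{\partial D}=f\Big\}.
\]
Physically, $\Lambda_\gamma f$ is the current through the surface of the body when the voltage $f$ is applied. One wants to learn as much as possible about $\gamma$ from $\Lambda_\gamma$.

A real device does not return $\Lambda_\gamma$, but $\Lambda_\gamma$ plus an error. Caro and Garcia \cite{CG} modelled this error by white noise, and showed that the boundary values of a scalar conductivity and of its normal derivative survive it. Their starting point was that corrupted data no longer lie on the graph of the true DN map. In dimension $d\geq3$ one might hope that they do not lie on the graph of \emph{any} DN map. Indeed, the kernel of $\Lambda_\gamma$ depends on $2d-2$ variables and $\gamma$ only on $d$, so exact data are expected to satisfy many identities, and these could serve to detect and to correct errors. To settle this one needs to know the range of $\gamma\mapsto\Lambda_\gamma$. As is usual in the study of the interior from noisy data \cite{KLMS,AN}, we take the medium to be homogeneous near the surface, and set
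\[
\cR=\{\Lambda_\gamma:\ \gamma\text{ is a conductivity, }\gamma=I\text{ in a neighbourhood of }\partial D\}.
\]

\begin{problem}\sl Decide which operators belong to $\cR$.\end{problem}

Our first theorem solves this problem for $d\geq 3$. We write $u_f$ for the harmonic extension of $f$.

\begin{theorem}\label{th:range}\sl Let $d\geq3$. A bounded operator $\Lambda:H^{1/2}(\partial D)\to H^{-1/2}(\partial D)$ belongs to $\cR$ if and only if
\begin{itemize}
\item[(i)] $\Lambda$ is symmetric;
\item[(ii)] there are a compact set $K\subset D$ and a constant $C$ such that
\[|\ip{(\Lambda-\Lambda_I)f}{f}|\leq C\int_K|\nabla u_f|^2\qquad\forall f\in H^{1/2}(\partial D);\]
\item[(iii)] the Schwartz kernel of $\Lambda$ is strictly negative off the diagonal.
\end{itemize}
In that case, the conductivity with DN map $\Lambda$ can be prescribed arbitrarily on any compact subset of $D$. If $\partial D$ is real-analytic, {\rm(ii)} may be replaced by
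\begin{itemize}
\item[(ii$'$)] $\Lambda1=0$, and $\Lambda-\Lambda_I$ has a real-analytic kernel.
\end{itemize}
\end{theorem}

Conditions (i) and (ii) imply that $\Lambda-\Lambda_I$ has a smooth kernel, so (iii) makes sense. The necessity of the three conditions is elementary. The content of the theorem is that there are no others.

The closest earlier result is due to Camar-Eddine and Seppecher \cite{CS}, who proved that for $d\geq3$ the Mosco closure of the diffusion energies consists of all the Dirichlet forms which vanish on constants. That is an approximation theorem, in which the contrast tends to infinity with the accuracy. In Theorem \ref{th:range} the whole operator is matched exactly by one uniformly elliptic conductivity. Nothing of the kind is true in the plane, where DN maps satisfy infinitely many further inequalities \cite{IM}.

The case $\Lambda=\Lambda_I$ already says that every object can be made invisible by a uniformly elliptic coating. The coating can even be chosen independently of the object.

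\begin{theorem}\label{th:cloak}\sl Let $d\geq3$, $0<r<R$ and $D=\{|x|<R\}$. There is a conductivity on $\{r<|x|<R\}$, equal to $I$ near $\partial D$, such that $\Lambda_\gamma=\Lambda_I$ for every conductivity $\gamma$ on $D$ which extends it.
\end{theorem}

The perfect cloak of Greenleaf, Lassas and Uhlmann \cite{GLU} is degenerate at its inner surface, while the uniformly elliptic cloaks of \cite{KSVW,AKLL} are only approximate. For $d=2$, Theorem \ref{th:cloak} is false by \cite{ALP}. Two different bounded scalar conductivities with the same DN map were recently constructed in \cite{OAI1} for $d=3$, and in \cite{CJLT} for $d\geq3$. These are specially built pairs, whose common DN map is not prescribed. In the matrix-valued class, Theorem \ref{th:range} shows that uniqueness up to a change of variables fails at \emph{every} point of $\cR$, the homogeneous medium included.

We can now answer the question about corrupted data.

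\begin{theorem}\label{th:noise}\sl Let $d\geq3$. The set $\cR$ is convex. If $\partial D$ is real-analytic and $\Lambda\in\cR$, there is $\epsilon>0$ such that $\Lambda+e\in\cR$ for every integral operator $e$ with $e1=0$ whose kernel is symmetric, real-analytic and bounded in absolute value by $\epsilon$.
\end{theorem}

The number $\epsilon$ does not depend on the radius of analyticity of $e$. For example, expand the white noise of \cite{CG} in eigenfunctions of the Laplacian of $\partial D$, keep any finite number of non-constant modes, and take the real symmetric part. Whenever the resulting kernel is bounded by $\epsilon$, the corrupted data are exact data, and no test of consistency can reveal the error.

Our conductivities are matrix-valued, and we give no estimate of their contrast. We do not claim exact realization by scalar conductivities. However, at finite precision the scalar class has the same range, with bounds that do not depend on the precision.

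\begin{theorem}\label{th:scalar}\sl Let $d\geq3$. An operator satisfies {\rm(i)--(iii)} if and only if it is the limit in norm of DN maps of scalar conductivities which have common upper and positive lower bounds and equal $1$ in a common neighbourhood of $\partial D$.
\end{theorem}

To prove Theorem \ref{th:range} we first approximate $\Lambda$ using thin rods, an idea taken from \cite{CS}. What is left is a very small nonlocal term in the energy. Our main contribution is a renormalization step which replaces such a term, exactly, by a conductivity together with a term of the same kind at a smaller scale. Successive steps modify disjoint sets and use the same materials, so the contrast remains bounded. The difficulty is that the nonlocal term has infinite rank and must be carried between distant points without any error. This is done by bundles of small handles, which surgery turns into ordinary conductivities. Handles were imitated by singular materials in the wormholes of \cite{GKLU}. We also use the duality between propagation of smallness and Runge approximation, as in \cite{RS}.

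For scalar conductivities, uniqueness goes back to Sylvester and Uhlmann \cite{SU} and reconstruction to Nachman \cite{Na}. For lower regularity see \cite{AP} when $d=2$ and \cite{CR,CJLT} when $d\geq3$. For regular matrix-valued conductivities, rigidity near the Euclidean metric is studied in \cite{Lin}, and uniqueness up to diffeomorphisms in the smooth class has been announced in \cite{OAI2}. The response matrices of circular planar networks were characterized in \cite{CIM}, and the range of the Calder\'on problem is approached through the Born approximation in \cite{CMMS}. The noise model of \cite{CG} was developed further in \cite{CM}.

The paper has four more sections. Section \ref{sec:approx} contains the approximation, Section \ref{sec:cables} the handles, and Section \ref{sec:renorm} the renormalization. The four theorems are proved in Section \ref{sec:proofs}.

\section{Approximating nonlocal energies by conductivities}\label{sec:approx}

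From now on $d\geq3$, $p=d-1$, and all functions and Hilbert spaces are real. We identify quadratic forms with symmetric bilinear forms and with symmetric operators. We write $E_\gamma(u)=\int\gamma\nabla u\cdot\nabla u$ and $E=E_I$, the integral being over the domain under consideration. For a form $\mathcal E$ on $H^1(\Omega)$ we put
\[\mathcal E^\Omega(u)=\inf\{\mathcal E(u+w):w\in H^1_0(\Omega)\},\]
and $H_\Omega u$ is the harmonic function in $u+H^1_0(\Omega)$.

A form $\sC$ \emph{acts on} a set $V$ if $\sC(u)=\ip{\sC\nabla u}{\nabla u}$ with a bounded symmetric operator $\sC$ on $L^2(V;\R^d)$. Let $V\subset\Omega$, and let $G_\Omega$ be the orthogonal projection onto $\nabla H^1_0(\Omega)$. If $\|\sC\|<1$, the Euler equation gives
\begin{equation}\label{eq:reduction}
\min_{w\in H^1_0(\Omega)}\big[E(w)+\sC(u+w)\big]=\sC_\Omega(u),\qquad \sC_\Omega=\sC(1+G_\Omega\sC)^{-1}.
\end{equation}
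In particular $(E+\sC)^\Omega(u)=(E+\sC_\Omega)(H_\Omega u)$. The form $\sC_\Omega$ also acts on $V$, and the correspondence is inverted for small norms by $\sC=\sC_\Omega(1-G_\Omega\sC_\Omega)^{-1}$.

We will use several times the following bound for the effect of a hole. Suppose that every $w\in H_0^1(\Omega)$ can be modified in $V\Subset\Omega$ to a function $\tilde w\in H^1_0(\Omega)$ with $\|\nabla\tilde w\|_{L^2(V)}\leq C_0\|\nabla w\|_{L^2(\Omega\setminus V)}$. If $u$ is harmonic, then $\int_{\Omega\setminus V}\nabla u\cdot\nabla w=-\int_V\nabla u\cdot\nabla\tilde w$, and therefore
\begin{equation}\label{eq:hole}
\int_{\Omega\setminus V}|\nabla(u+w)|^2\geq E(u)-(1+C_0^2)\int_V|\nabla u|^2 .
\end{equation}

In the rest of this section $V\Subset V^+\Subset\Omega$ are bounded open sets, $V$ is smooth and connected, and every component of $\R^d\setminus\overline V$ has points outside $\overline\Omega$. For a form $\cA\geq0$ on $H^{1/2}(\partial V)$ which vanishes on constants, set
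\[
m_\cA(u)=\inf\Big\{\int_{\Omega\setminus V}|\nabla v|^2+\cA(v|_{\partial V}):\ v\in u+H^1_0(\Omega)\Big\}.
\]

\begin{lemma}\label{lem:rods}\sl Let $\cA(f)=\frac12\iint_{\partial V\times\partial V}j(x,y)(f(x)-f(y))^2$, where $j$ is symmetric and continuous off the diagonal, and $0\leq j\leq C|x-y|^{-d}$. For every $\epsilon>0$ there is a conductivity $\gamma$, equal to $I$ outside $V$, such that
\[|E_\gamma^\Omega(u)-m_\cA(u)|\leq\epsilon\int_{V^+}|\nabla H_\Omega u|^2\qquad\forall u\in H^1(\Omega).\]
If $\partial V$ is connected, $\gamma$ can be prescribed on a compact set $K_0\subset V$.
\end{lemma}

\begin{proof}
We may suppose that $u$ is harmonic. Take a smooth connected $V_1$ with $V\Subset V_1\Subset V^+$. For every form $\cA'\geq 0$ vanishing on constants,
\begin{equation}\label{eq:uniform}
|m_{\cA'}(u)-E(u)|\leq C\int_{V_1}|\nabla u|^2
\end{equation}
with $C$ independent of $\cA'$. The lower bound is \eqref{eq:hole}. For the upper bound use $v=u-\chi(u-\bar u)$, where $\chi\in C_c^\infty(V_1)$ equals $1$ on $V$ and $\bar u$ is the mean over $V_1$.

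Write $\cA_n\to\cA$ if $\cA_n(f)\to\cA(f)$ for Lipschitz $f$, and $\liminf\cA_n(f_n)\geq\cA(f)$ whenever $f_n\to f$ in $L^2(\partial V)$. This implies $m_{\cA_n}(u)\to m_\cA(u)$. Indeed, competitors which are smooth near $\partial V$ give the upper limit, and almost minimizers have traces bounded in $H^{1/2}(\partial V)$, which gives the lower limit. The convergence is uniform on the set of harmonic $u$ with $\int_{V^+}|\nabla u|^2\leq1$, by \eqref{eq:uniform} and because their gradients form a totally bounded subset of $L^2(V_1)$. It is thus enough to reach $\cA$ from DN forms on $\partial V$ by three successive limits of this kind.

First, $j$ is an increasing limit of continuous symmetric kernels. Their forms are continuous on $L^2$, so they converge to $\cA$. We may therefore assume $j$ continuous.

Second, divide $\partial V$ into $n$ sets $P_i$ of diameter at most $Cn^{-1/p}$, each containing a disc of radius $cn^{-1/p}$. In $P_i$ choose $n$ disjoint closed discs $P_{ik}$ of radius $c'n^{-2/p}$, and parametrize them by the unit ball $Z\subset\R^p$ using scaled normal coordinates $X_{ik}$. Put
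\[
\cA_n(f)=\sum_{i<k}\frac{c_{ik}}{|Z|}\int_Z(f\circ X_{ik}-f\circ X_{ki})^2,\qquad c_{ik}=\iint_{P_i\times P_k}j .
\]
Since $c_{ik}\leq C|P_{ik}|$, these forms are uniformly bounded on $L^2$. They converge to $\cA$ on continuous functions. Hence $\cA_n\to\cA$.

Third, fix $n$. As $d\geq3$, the discs $P_{ik}$ and $P_{ki}$ can be joined by pairwise disjoint arcs in $V$, which avoid $K_0$ if we keep them close to a connected $\partial V$. Thickening the arcs, and widening them near their ends, we get disjoint smooth embeddings of $Z\times[0,1]$ with end maps $X_{ik}$ and $X_{ki}$. (One of these may have to be composed with a reflection, which does not affect the second step.) On each rod take the push-forward of $c_{ik}|Z|^{-1}e_d\otimes e_d$. Add $\delta I$ on $V\setminus K_0$, and use the prescribed conductivity on $K_0$. The resulting DN form is at least $\cA_n$. It is at most $\cA_n(f)+O(\delta)$ for Lipschitz $f$, as shown by a Lipschitz extension which is affine on the fibres of the rods and vanishes near $K_0$. Let $\delta\to0$.
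\end{proof}

\begin{remark}\label{rem:family} Let $j$ range over a compact set of strictly positive continuous kernels. For fixed $n$ and $\delta$ the conductivity above depends continuously on $j$, and $j\leq(1+\theta)j'$ implies $\gamma\leq(1+\theta)\gamma'$ for $\theta\geq 0$. Choosing $n,\delta$ for a fine finite net of kernels, we get a continuous family of conductivities with $|E^\Omega_\gamma-m_\cA|\leq\epsilon E^\Omega$.
\end{remark}

We recall two classical facts \cite{Doob,Zhao}. The kernel $k$ of the DN map of the Laplacian on $V$ satisfies
\begin{equation}\label{eq:douglas}
c|x-y|^{-d}\leq-k(x,y)\leq C|x-y|^{-d},\qquad E^V(f)=-\frac12\iint k(x,y)(f(x)-f(y))^2,
\end{equation}
and the constants are uniform under small smooth deformations of $V$. The second identity clearly holds also for a form with a smooth kernel which annihilates the constants.

\begin{lemma}\label{lem:small}\sl Let $K\subset V$ be compact. There is $\delta>0$ with the following property. For every $\epsilon>0$ there is a finite set of conductivities, equal to $I$ outside $V$, such that for each $\sC$ acting on $K$ with $\|\sC\|\leq\delta$, one of them satisfies
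\[|E_\gamma^\Omega(u)-(E+\sC)^\Omega(u)|\leq\epsilon\int_{V^+}|\nabla H_\Omega u|^2\qquad\forall u\in H^1(\Omega).\]
\end{lemma}

\begin{proof}
By \eqref{eq:reduction}, $(E+\sC)^V-E^V$ has a smooth kernel of size $O(\delta)$ on $\partial V\times\partial V$. By \eqref{eq:douglas}, Lemma \ref{lem:rods} applies to $\cA=(E+\sC)^V$, and $m_\cA=(E+\sC)^\Omega$. Restriction of harmonic gradients from $V^+$ to $K$ is compact. So the forms $\sC_\Omega$ are totally bounded for the norm in the statement, and finitely many conductivities suffice.
\end{proof}

\section{Transmitting signals along cables}\label{sec:cables}

In this section we build conductivities which connect two distant balls through infinitely many channels. We begin with two facts about harmonic functions. The singular values of a compact operator are denoted by $s_1\geq s_2\geq\dots$, and $\lambda Q$ is the concentric dilate of a cube $Q$.

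\begin{lemma}\label{lem:sampling}\sl Let $Q$ be a unit cube, let $0<\rho\leq g$ be small, and let $\Sigma\subset2Q$ be a union of balls of radius $\rho$ such that every point of $\frac54Q$ is within distance $g$ of one of the centres. Put $\kappa=\exp(-c/(g\log(2g/\rho)))$, with a suitable $c=c(d)>0$. If $F\in L^2(Q;\R^d)$ and $\|F\|\leq e^{-t}\leq1$, there are $F'\in L^2(\Sigma;\R^d)$, $F''\in L^2(2Q;\R^d)$ and $\varphi\in H^1_0(2Q)$ such that
\[\ip{F}{\nabla u}=\ip{F'+F''+\nabla\varphi}{\nabla u}\qquad\forall u\in H^1(2Q),\]
\[\|F'\|+\|\nabla\varphi\|\leq Ce^{-t/2},\qquad\|F''\|\leq Ce^{-t/(2\kappa)},\qquad C=C(d,g,\rho).\]
\end{lemma}

\begin{proof}
Let $v$ be harmonic in $2Q$, and put $X=\|\nabla v\|_{L^2(\Sigma)}$, $Y=\|\nabla v\|_{L^2(2Q)}$. Let $m_i$ be the supremum of $|\nabla v|$ on the $5gi$-neighbourhood of $Q$. The three balls inequality with radii $\rho,2g,4g$ gives $m_i\leq CX^\theta m_{i+1}^{1-\theta}$ for $i\leq c/g$, where $\theta=\log2/\log(4g/\rho)$. Iterating,
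\[\|\nabla v\|_{L^2(Q)}\leq CX^{1-\kappa}Y^\kappa\leq C\big(e^{t/2}X+e^{-t(1-\kappa)/(2\kappa)}Y\big).\]
The Hahn--Banach theorem provides $F',F''$ such that $F-F'-F''$ is orthogonal to all harmonic gradients. Let $\nabla\varphi=G_{2Q}(F-F'-F'')$.
\end{proof}

The harmonic polynomials of degree at most $k$ form a space of dimension comparable to $k^p$. By Taylor expansion, restriction of harmonic gradients from an open set to a compact subset therefore satisfies
\begin{equation}\label{eq:taylor}
s_j\leq C'\exp(-c(j/m)^{1/p}),\qquad c=c(d),\quad C'=C'(d,m),
\end{equation}
if the subset is covered by $m$ balls whose triples lie in the open set. Near a curve the decay is much faster.

\begin{lemma}\label{lem:tube}\sl Fix a compact polygonal curve in an open set $\Omega$, and $L>0$. If $r$ is small enough, restriction of harmonic gradients from $L^2(\Omega)$ to the $r$-neighbourhood of the curve satisfies $s_j\leq\exp(-Lj^{1/p})$ for all $j\geq1$.
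\end{lemma}

\begin{proof}
By a finite covering and scaling, it suffices to treat harmonic functions $w$ of norm at most $1$ in $L^2(B(0,1))$, and the part of the $x_1$-axis in $B(0,1/4)$. The Taylor polynomial $w_k$ of degree $k$ has norm at most $1$, and $|w-w_k|\leq C2^{-k}$ on $B(0,1/3)$. Require that $w_k$ and $\partial_dw_k$, restricted to $x_d=0$, contain no monomial of degree less than $m$ in $(x_2,\dots,x_{d-1})$. These are at most $2(k+1)m^{d-2}$ linear conditions. The equation $\Delta w_k=0$ then forces $w_k$ to vanish to order $m$ on the axis, so $|w_k|\leq C(Cr)^m$ on the $r$-neighbourhood. Hence, for $t\geq 1$, at most $Ct(1+t/|\log r|)^{d-2}$ singular values exceed $e^{-t}$. None does if $t\leq\frac12|\log r|$, because the norm is at most $Cr^{p/2}$. So their number is always at most $Ct^p|\log r|^{2-d}$.
\end{proof}

We now fix the conventions for this section and the next. There are two parameters: an even integer $N\geq N_0(d)$ and a number $T\geq T_0(d,N)$. The constants $c,C$ depend only on $d$, and $C_N$ depends only on $d$ and $N$. The symbol $\poly$ stands for a quantity bounded by $N^C$. An operator or form has \emph{type} $(a,\lambda)$ if
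\[s_j\leq\exp\big(-\max\{aT,\lambda j^{1/p}\}\big)\qquad\forall j\geq1 .\]
We always have $a\geq c$. Since $T$ is chosen after $N$, composition with operators of norm at most $C_N$ gives type $(a/2,\lambda/2)$, and a sum of $m\leq C_N$ operators of type $(a,\lambda)$ has type $(a/2,\lambda/(2m))$. We call \emph{negligible} anything of type $(e^{c\sqrt N},e^{c\sqrt N})$. This notion tolerates polynomial losses in both parameters. We also put
\[k_0=\lceil T\log N\rceil,\qquad n=\lceil e^NT\rceil .\]
A form of rank at most $Ck_0^p$ and norm at most $C_Ne^{-n/2}$ is negligible.

Given a length $h$, a \emph{core} $\Gamma$ is a union of at most $\poly$ edges and closed cubes of the lattice $100h\Z^d$, which is either a connected graph or one of the dumbbells described below. We write $\Gamma^r$ for its open $r$-neighbourhood in the maximum norm. The \emph{solid} of $\Gamma$ is $\Omega=\Gamma^{10h}$, and its \emph{collar} is $\Gamma^{10h}\setminus\Gamma^{5h}$. As $d\geq3$, the collar is made of $\poly$ cubes of side $h$ connected through their faces. By a cut-off and Poincar\'e's inequality,
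\begin{equation}\label{eq:collar}
\|\nabla H_\Omega u\|_{L^2(\Omega)}\leq C_N\|\nabla u\|_{L^2(\Gamma^{10h}\setminus\Gamma^{5h})}.
\end{equation}
For given $N$ there are finitely many cores up to translation and dilation, so all constants and choices can be made uniformly in the core.

Let $\rho=100\lceil\sqrt N\rceil h$. A \emph{dumbbell} is a simple path in the lattice $100d\rho\Z^d$, with ends $x_1,x_2$, together with two \emph{heads}, the cubes of half-side $2\rho$ centred at $x_1,x_2$. Let $B_i,B_i',B_i''$ be the balls with centre $x_i$ and radii $\rho$, $4d\rho$, $8d\rho$, and let $B''=B_1''\cup B_2''$. Let $\cB_i$ be the space of harmonic functions on $B_i'$ of finite energy which vanish at $x_i$, normed by the energy.

If $\sC$ acts on the heads and $\|\sC\|\leq1/4$, we regard $W=\sC_{B''}$ as a form on $\cB_1\oplus\cB_2$, with blocks $W_{ik}$. We say that $W$ is a \emph{cable} if there is a conductivity $\gamma$, equal to $I$ outside $\Gamma^{2h}$, such that $(E+\sC)^\Omega-E_\gamma^\Omega$ is negligible with respect to the energy in $\Omega$.

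Identify $\cB_1$ and $\cB_2$ by translation, write $b^k$ for the homogeneous part of degree $k$ of $b$, and set
\[W^0(b_1,b_2)=2\sum_{k>k_0}(8d)^{-2k}\ip{b_1^k}{b_2^k}.\]
Then $s_j(W^0_{12})\geq\exp(-Ck_0-Cj^{1/p})$.

\begin{proposition}\label{prop:cables}\sl For every dumbbell:
\begin{itemize}
\item[(a)] for each $\epsilon>0$ there is a cable $W$ with $\|W-W^0\|\leq\epsilon$;
\item[(b)] there is a cable $W$ with $\|W\|\leq e^{-n/2}$ and $s_j(W_{12})\geq\exp(-Cn-Cj^{1/p})$ for all $j$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of (a)]
We may assume $\epsilon\leq e^{-n}$. The form $W^0$ is induced by an operator on $L^2(B_1\cup B_2;\R^d)$ of norm at most $C4^{-k_0}$. So $W^0=\sC^0_{B''}$, where $\sC^0$ acts on $B_1\cup B_2$ and has the same bound.

Choose $r<h$, independent of $T$, by Lemma \ref{lem:tube} with $L=e^N$. Choose $V\Subset V^+$ as in Section \ref{sec:approx}, containing $\overline B_1\cup\overline B_2$ and contained in the union of the heads and the $r$-neighbourhood of the path. For large $T$, Lemma \ref{lem:small} gives $\gamma$ with
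\[E^\Omega_\gamma(u)=(E+\sC^0_\Omega+\mathsf R)(H_\Omega u),\]
where $\mathsf R$ acts on $V^+$ and $\|\mathsf R\|\leq c\epsilon$. Let $\mathsf R'$ be the compression of $\mathsf R$ to the heads. The terms of $\mathsf R-\mathsf R'$ contain a restriction to the $r$-neighbourhood of the path, so they are negligible on harmonic functions. Define $\sC$ by $\sC_\Omega=\sC_\Omega^0+\mathsf R'$. Then $W=\sC_{B''}$ is a cable, and $\|W-W^0\|\leq\epsilon$ by \eqref{eq:reduction}.
\end{proof}

\begin{proof}[Proof of (b)]
Rescale so that $\rho=1$. Choose a piecewise affine embedding of the box $[-1,1]^p\times[-1,2]$ into $\Gamma^h$ which follows the path and which, near the slices at heights $0$ and $1$, is a similarity of ratio $1/d$ sending the centre of the slice to $x_1$ and $x_2$, respectively. We use the coordinates $(x',z)$ of the box. The two similarities identify $B_1$ and $B_2$ with one ball $B$, in which the slices lie in a hyperplane through the centre. They identify $\cB_1$ with $\cB_2$ as well.

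Let $\eta=e^{-n}$. In both slices take the discs $|x'-q|\leq\eta$, for $q\in n^{-1}\Z^p\cap(-1,1)^p$. Cut $\Omega$ along these discs, and glue the upper face of each one to the lower face of its twin in the other slice. Call the result $\tilde\Omega$, and its Dirichlet integral $\tilde E$. The space $\tilde\Omega$ is flat away from the rims, and each segment $\{q\}\times[0,1]$ has become a closed polygonal loop in the flat part.

\emph{Step 1: the form $W$.} Let $u_1,u_2$ be the restrictions to $B_1,B_2$ of a function on $\tilde\Omega$. The gluing conditions say that $u_1+u_2$ has no jump across the discs, and that $u_1-u_2$ has opposite traces on their two faces. For $f$ harmonic in $B$, let $E(f)+\Theta(f)$ be the least energy of a function with the boundary values of $f$ and with opposite traces on the two faces of each disc. Minimizing inside $B_1\cup B_2$, we obtain
\[\tilde E^\Omega=\big(E+\tfrac12\Theta(f)\big)^\Omega,\qquad f=H_{B}u_1-H_{B}u_2 .\]
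Cutting off $f$ near the discs gives an upper bound for $\Theta$, and \eqref{eq:hole} for small balls around the discs gives a lower bound. They yield
\[|\Theta(f)|\leq Cn^p\eta^{d-2}\|f\|^2_{H^1(B)}\leq e^{-2n/3}\|f\|_{H^1(B)}^2.\]
Put $\Theta_0(v)=\Theta(H_Bv-(H_Bv)(0))$ and $\sC(u)=\frac12\Theta_0(u_1-u_2)$. This form acts on $B_1\cup B_2$, and $W=\sC_{B''}$ has norm at most $e^{-n/2}$. The difference $\sC-\frac12\Theta(f)$ has rank at most $2$ and norm at most $C_Ne^{-2n/3}$. By the resolvent identity the same is true of $(E+\sC)^\Omega-\tilde E^\Omega$, which is therefore negligible.

\emph{Step 2: the lower bound.} Separating sums and differences in \eqref{eq:reduction},
\[W(b_1,b_2)=W_*(b_1-b_2),\qquad W_*(b)=\tfrac12\min_{w\in H_0^1(B_1'')}\big[E(w)+\Theta_0(b+w)\big],\]
so $W_{12}=-W_*$. If $f$ is even with respect to the hyperplane of the discs, so is the minimizer defining $\Theta(f)$, which must then vanish on the discs. Thus, by the trace inequality,
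\[\Theta(f)=\min\{E(w):w\in H^1_0(B),\ w=-f\text{ on the discs}\}\geq c\|f\|^2_{L^2(\mathrm{discs})}.\]
For even $b\in\cB_1$ the minimizer in $W_*(b)$ is even, and $0\leq\Theta_0\leq E$ on even functions. Hence $W_*(b)\geq\frac14\Theta_0(b)\geq c\|b\|^2_{L^2(\mathrm{discs})}$.

We now use a Cartan type estimate. Let $S$ be the union of the intervals of half-length $\eta/d$ centred at $i/n$, $|i|<n$. For every complex $\zeta$, the mean over $x\in S$ of $\log(|x-\zeta|/(1+|\zeta|))$ is at least $-C$. This is clear if $|\zeta|\geq 2$. Otherwise the nearest interval contributes at least $-C|\log\eta|/n=-C$, and the others at least $Cn^{-1}\sum_{i\leq2n}\log(ci/n)\geq-C$. By factorization, polynomials of degree at most $k$ in one variable satisfy $\sup_{[-1,1]}|\cdot|\leq C^k\sup_S|\cdot|$. Applying this in each variable gives the same estimate for $[-1,1]^p$ and $S^p$.

Let $b\in\cB_1$ be an even harmonic polynomial of degree at most $k$, and $b_0$ its restriction to $z=0$. Then $b=\sum_i(-1)^iz^{2i}\Delta^ib_0/(2i)!$, so
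\[\|b\|_{\cB_1}\leq C^k\sup_{[-1,1]^p}|b_0|\leq C^k\sup_{S^p}|b_0|\leq C^k\eta^{-p/2}\|b_0\|_{L^2(S^p)}.\]
The set $S^p$ lies in the discs, and these polynomials form a space of dimension at least $ck^p$. The min--max principle gives the stated bound for $s_j(W_{12})$.

\emph{Step 3: surgery.} Let $0<r<\eta/4$. Around each loop remove the solid torus $\{|x'-q|<r\}\times[0,1]$ from $\tilde\Omega$. To its boundary $S^{d-2}\times S^1$ attach a cap $S^{d-2}\times\mathbb D$, where $\mathbb D$ is a planar polygon. We claim that the new space is bi-Lipschitz equivalent to $\Omega$, by a map which is the identity outside the cylinders $\{|x'-q|\leq2\eta\}\times[-\frac12,\frac32]$.

In such a cylinder the construction is invariant under rotations about the axis. In the variables $(s,z)$, $s=|x'-q|$, we start from the rectangle $[0,2\eta]\times[-\frac12,\frac32]$, make two slits from the axis $s=0$, and glue them crosswise. This gives a polyhedral annulus. One of its boundary curves is the loop. The other consists of the three outer sides of the rectangle and the two remaining pieces of the axis, joined end to end. Removing the strip $s<r$ along the loop and attaching $\mathbb D$ produces a polyhedral disc. There is a piecewise affine homeomorphism of this disc onto the rectangle which is the identity on the three outer sides, and so maps the axis to the axis. Give $s$ the value $r$ on $\mathbb D$. On both discs $s$ is then comparable to the distance from the axis. So the product of the homeomorphism with the identity of $S^{d-2}$ is bi-Lipschitz for the metrics of revolution. This proves the claim.

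Give the new space the energy $\tilde E$ outside the caps, and $\delta$ times the Dirichlet integral on the caps. Its push-forward to $\Omega$ is $E_\gamma$ for a conductivity $\gamma$ equal to $I$ outside $\Gamma^h$.

Let $\tilde u$ be the minimizer for $\tilde E^\Omega(u)$, and let $Y_r$ be the union of the tubes $s<2r$ around the loops. For $\delta$ small depending on $r$,
\begin{equation}\label{eq:surgery}
|E_\gamma^\Omega(u)-\tilde E^\Omega(u)|\leq C_N\int_{Y_r}|\nabla\tilde u|^2 .
\end{equation}
For the upper bound, extend $\tilde u$ over the caps. Since $\{r<s<2r\}$ is connected around each loop, this costs at most $\delta C(N,r)\int_{Y_r}|\nabla\tilde u|^2$. For the lower bound, discard the caps and apply \eqref{eq:hole} on $\tilde\Omega$. The constant $C_0$ is independent of $r$: if $\bar w$ is the mean of $w$ over $S^{d-2}$, take $\tilde w(s)=\bar w(2r-s)+(s/r)(w-\bar w)(2r-s)$ and use Poincar\'e's inequality on $S^{d-2}$.

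Finally, $\tilde u$ is harmonic near the loops, and $\tilde E(\tilde u)\leq2E(u)$ by Step 1. Lemma \ref{lem:tube} with $L=n$, used in finitely many flat charts, shows that the right side of \eqref{eq:surgery} is a negligible form when $r$ is small. Together with Step 1, this shows that $W$ is a cable.
\end{proof}

\section{Removing a nonlocal correction}\label{sec:renorm}

Here we show that a small nonlocal term in the energy can be replaced exactly by a conductivity.

A \emph{region} $\cQ$ is a finite set of closed cubes of a grid, called cells. We put $U(\cQ)=\bigcup_{Q\in\cQ}5Q$. The distance $\dist(Q,Q')$ is the least number of steps from $Q$ to $Q'$, each step joining two cells of $\cQ$ which touch. A \emph{correction} on $\cQ$ is a form
\[
\cC(u,\sigma)=\sum_Q\ip{J_Q\sigma_Q}{\sigma_Q}+\sum_{Q,Q'}\ip{S_{QQ'}z_{Q'}}{z_Q},\qquad z_Q=(\nabla u|_Q,\sigma_Q).
\]
Each \emph{hidden variable} $\sigma_Q$ lies in a Hilbert space with a symmetric involution $J_Q$. The correction has \emph{range} $r$ if $S_{QQ'}=0$ for $\dist(Q,Q')>r$, and type $(a,\lambda)$ if all the $S_{QQ'}$ have this type. It is \emph{admissible} if it has range $N$ and type $(1,1/N)$. In that case $\|S\|\leq\poly\,e^{-T}$. So taking the critical value in $\sigma$ leaves a form which acts on $U(\cQ)$ with norm at most $1/2$.

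\begin{proposition}\label{prop:main}\sl Let $N\geq N_0(d)$ be even and $T\geq T_0(d,N)$. Let $\cC$ be an admissible correction on $\cQ$, with $U=U(\cQ)\subset D$. There is a conductivity $\gamma^\sharp$ on $U$ with the following property. Let $\gamma$ be any conductivity on $D$ equal to $I$ on $U$, and let $\tilde\gamma$ equal $\gamma^\sharp$ on $U$ and $\gamma$ elsewhere. Then the critical value of $E_\gamma+\cC$ under the condition $u|_{\partial D}=f$ is $\ip{\Lambda_{\tilde\gamma}f}{f}$, for every $f$.
\end{proposition}

We call two forms \emph{equivalent} if they have the same critical values for every boundary datum $f$. The following operations preserve equivalence:
\begin{itemize}
\item an invertible linear change of variables which does not change $u|_{\partial D}$;
\item elimination of variables on which the form is nondegenerate;
\item \emph{naming} a linear expression $Az$ in the variables $z$, that is, replacing it by a new variable $x$ and adding $2\ip{y}{x-Az}$ with a new multiplier $y$.
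\end{itemize}
In the last case $(x,y)$ is a hidden variable with involution $(x,y)\mapsto(y,x)$.

In the lemmas below we rescale so that the cells are those of the grid $\Z^d$. None of the constructions will depend on $\gamma$ outside $U(\cQ)$.

\subsection*{Normal form}
Let $\cC$ have range $\poly$ and type $(a,1/\poly)$, with $a\geq1$. By the singular value decomposition, the second sum in $\cC$ consists of terms $e^{-4t}l_\alpha(z)l_\beta(z)$, where $l_\alpha,l_\beta$ are unit functionals, each on one cell. Put $t_\alpha=t_\beta=t$. Name each $-e^{-t_\alpha}l_\alpha(z)$ as $x_\alpha$, and then eliminate the old hidden variables using $J_Q^{-1}=J_Q$. With $\xi_\alpha=(x_\alpha,y_\alpha)\in\R^2$, the correction becomes
\begin{equation}\label{eq:normal}
\ip{(J+S)\xi}{\xi}+2\sum_\alpha y_\alpha\ip{F_\alpha}{\nabla u},\qquad\ip{J\xi}{\xi}=2\sum_\alpha x_\alpha y_\alpha .
\end{equation}
Each index $\alpha$ belongs to a cell $Q_\alpha$, which supports $F_\alpha$. The range is unchanged, and
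\begin{equation}\label{eq:levels}
\begin{gathered}
\|F_\alpha\|\leq e^{-t_\alpha},\qquad|S_{\alpha\beta}|\leq2e^{-t_\alpha-t_\beta},\qquad t_\alpha\geq aT/4,\\
\#\{\alpha:Q_\alpha=Q,\ t_\alpha\leq t\}\leq\poly\cdot t^p .
\end{gathered}
\end{equation}

\subsection*{Inserting solids}
A term is \emph{local} if it involves only the hidden variables of, and $\nabla u$ on the cubes $3Q$ for, cells $Q$ within distance $\poly$ of one cell. Our sums of local terms will always have at most $\poly$ terms for each cell.

Let $1/h\leq\poly$ be a large even integer, and let disjoint cores be given in $\bigcup2Q$. For each core $\Gamma$, with solid $\Omega$, let $\sC_\Gamma$ act on $\Gamma^h$ with norm at most $1/4$, and let $\gamma_\Gamma$ equal $I$ outside $\Gamma^{2h}$. Consider a form
\begin{equation}\label{eq:before}
E_\gamma(u)+\sum_\Gamma\sC_\Gamma(u)+\ip{J\sigma}{\sigma}+\mathcal S(u,\sigma),
\end{equation}
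where $\mathcal S$ is a sum of local terms. Let $\gamma'$ equal $\gamma_\Gamma$ on each solid and $\gamma$ elsewhere. Let $\hat u$ be obtained from $u$ by minimizing $E+\sC_\Gamma$ in each solid. Then \eqref{eq:before} is equivalent to
\begin{equation}\label{eq:after}
E_{\gamma'}(u)+\sum_\Gamma\big[(E+\sC_\Gamma)^\Omega-E_{\gamma_\Gamma}^\Omega\big](u)+\sum_\Gamma\|w_\Gamma\|^2+\ip{J\sigma}{\sigma}+\mathcal S\Big(\hat u+\sum_\Gamma w_\Gamma,\sigma\Big).
\end{equation}
Here $w_\Gamma\in H^1_0(\Omega)$, normed by $E+\sC_\Gamma$, is a new hidden variable. Indeed, only the first term of \eqref{eq:after} changes when an element of $H_0^1(\Omega)$ is added to $u$. Minimizing over such elements gives \eqref{eq:before} evaluated at $\hat u+\sum w_\Gamma$.

Let $\cQ'$ consist of the cubes of the grid $h\Z^d$ which lie in $\bigcup3Q$ and meet no $\Gamma^{5h}$. Then $U(\cQ')\subset U(\cQ)\setminus\bigcup\Gamma^{3h}$, so $\gamma'=I$ on $U(\cQ')$. By \eqref{eq:collar}, the brackets in \eqref{eq:after} and $\nabla\hat u|_\Omega$ can be expressed through $\nabla u$ on the collars, by operators of norm at most $C_N$. Attach every hidden variable to a nearby cell of $\cQ'$. A chain of small cubes which enters some $\Gamma^{5h}$ can be diverted through the collar, so local terms have range $\poly$ in $\cQ'$. Thus \eqref{eq:after} is $E_{\gamma'}$ plus a correction on $\cQ'$ of range $\poly$. The parameters in the type of each term of $\mathcal S$ are at worst halved, and terms which do not involve $\nabla u$ in the solids are unchanged.

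\medskip
The renormalization has two halves. The first makes the correction much smaller, at the price of polynomial losses in everything else.

\begin{lemma}\label{lem:A}\sl Let $\cC$ be admissible on $\cQ$, and let $\gamma=I$ on $U(\cQ)$. Then $E_\gamma+\cC$ is equivalent to $E_{\gamma'}+\cC'$, where $\cC'$ is a correction of range $\poly$ and type $(cN,1/\poly)$ on a region $\cQ'$, and
\begin{equation}\label{eq:step}
\begin{gathered}
U(\cQ')\subset U(\cQ),\qquad\gamma'=I\text{ on }U(\cQ'),\qquad\gamma'=\gamma\text{ outside }U(\cQ),\\
\text{the ellipticity bounds of $\gamma'$ on $U(\cQ)$ depend only on $d,N,T$.}
\end{gathered}
\end{equation}
Moreover $|U(\cQ')|\leq(1-1/\poly)|U(\cQ)|$.
\end{lemma}

\begin{proof}
Use the normal form. Put $\sa u=(\ip{F_\alpha}{\nabla u})_\alpha$, and identify a sequence $(y_\alpha)$ with $((0,y_\alpha))$. Let $\delta=e^{-T/10}$. By \eqref{eq:levels} and Schur's test, $\|S\|\leq\delta$. Eliminating $\xi$ gives
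\[E_\gamma(u)+\ip{Z\sa u}{\sa u},\qquad Z=-(J+S)^{-1}=\sum_{j\geq0}Z_j,\quad Z_j=-(-JS)^jJ.\]
Put $Z^<=\sum_{j<N}Z_j$. Then $Z-Z^<=Y_1(1-Y_0)^{-1}Y_2$, where
\[Y_0=(-JS)^N,\qquad Y_1=-(-JS)^{N/2},\qquad Y_2=(-JS)^{N/2}\sum_{j<N}(-JS)^jJ .\]
So the contribution of $Z-Z^<$ is the critical value in $(x,y)$ of
\begin{equation}\label{eq:tail}
2\ip{y}{x}-2\ip{y}{Y_0x+Y_2\sa u}+\ip{Y_1x}{\sa u}.
\end{equation}
The $Y_i$ have range at most $2N^2$ and norm at most $2\delta^{N/2}$, and contain a factor $S$. Hence \eqref{eq:tail} is a correction of range $\poly$ and type $(cN,1/\poly)$. It remains to deal with $Z^<$.

We assign a core to each cell $P$. Choose integers $1\leq c_P<\bar c\leq\poly$ which differ for distinct cells within distance $10N^2$ in the maximum norm. Let $g=1/N$, $\ell=g/\bar c$ and $h=\ell/100$. Let $\Gamma_P$ be the union of those edges of the lattice $g\Z^d+c_P\ell(1,\dots,1)$ which lie in some $2Q$ with $\dist(Q,P)\leq N^2$. These graphs are connected. They are pairwise disjoint, because a point of $\Gamma_P$ has $d-1>d/2$ coordinates congruent to $c_P\ell$ modulo $g$.

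For $\dist(Q_\alpha,P)\leq N^2$, apply Lemma \ref{lem:sampling} to $F_\alpha$, with the balls of radius $h$ at the vertices of $\Gamma_P$ in $\frac32Q_\alpha$. We get $F'_{\alpha P},F''_{\alpha P},\varphi_{\alpha P}$, with $\kappa\leq e^{-cN/\log N}$. Define
\[\mu'=\sa v,\qquad\mu''_{\alpha P}=\ip{\nabla\varphi_{\alpha P}}{\nabla v},\qquad\mu=(\mu',\mu''),\qquad\varphi\zeta=\sum\zeta_{\alpha P}\varphi_{\alpha P},\]
and attach the index $(\alpha,P)$ to $Q_\alpha$. The part of $v\mapsto\mu$ belonging to one cell has type $(c,1/\poly)$. The matrices $G=\varphi^*\varphi$ and $G'=\sa\varphi$ have range $1$ and norm at most $\delta$.

For a matrix $L$ of norm at most $C_N$, the substitution $u=v+\varphi L\mu$ is invertible. It turns $E_\gamma(u)+\ip{Z^<\sa u}{\sa u}$ into $E_\gamma(v)$ plus
\begin{equation}\label{eq:series}
2\ip{\mu''}{L\mu}+\ip{GL\mu}{L\mu}+\ip{Z^<(\mu'+G'L\mu)}{\mu'+G'L\mu}.
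\end{equation}
We regard this as a form in a free variable $\mu$, and construct $L=\sum_{j<N}L_j$ recursively. Give order $1$ to $G,G'$, and order $j$ to $Z_j,L_j$. For $j<N$, the part of \eqref{eq:series} of order $j$ is $2\ip{\mu''}{L_j\mu}+M_j(\mu)$, where $M_j$ involves only the $L_i$ with $i<j$. If each of these has range $iN$ and norm at most $C_N\delta^i$, then $M_j$ has range $jN$ and norm at most $C_N\delta^j$. Let $X_{jP}(\mu')$ be the sum of the terms $(M_j)_{\alpha\beta}\mu'_\alpha\mu'_\beta$ with $Q_\alpha=P$, and write $\mu_P''=(\mu''_{\alpha P})_\alpha$. The form
\[\sum_PX_{jP}(\mu'-\mu''_P)-M_j(\mu)\]
is well defined since $jN\leq N^2$, and it vanishes when $\mu''=0$. So it equals $2\ip{\mu''}{L_j\mu}$ for a matrix $L_j$ of range $jN$ and norm at most $C_N\delta^j$. This completes the recursion.

With $X_P=\sum_{j<N}X_{jP}$, the form \eqref{eq:series} is now $\sum_PX_P(\mu'-\mu''_P)$ plus the terms of order at least $N$. These have range $\poly$ and norm at most $C_N\delta^N$. As forms in $v$ they are thus sums of local terms of type $(cN,1/\poly)$. The substitution preserves this property of \eqref{eq:tail} as well. Moreover,
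\[\mu'_\alpha-\mu''_{\alpha P}=\ip{F'_{\alpha P}+F''_{\alpha P}}{\nabla v},\]
and the terms containing $F''$ are negligible. What remains of $X_P$ is a form $\sC_P$ which acts on $\Gamma_P^h$ and has norm at most $C_N\delta$.

For large $T$ we can apply Lemma \ref{lem:small} to $\sC_P$, with $\overline{\Gamma_P^h}\subset V\subset\Gamma_P^{2h}$, $V^+=\Gamma_P^{3h}$ and $\epsilon=e^{-NT}$. By \eqref{eq:taylor} the error has type $(cN,1/\poly)$. Up to translations, the conductivities belong to a finite set depending only on $d,N,T$. Inserting the solids gives $\gamma'$ and $\cC'$. Each cell of $\cQ$ contains a cube of side $h$ missed by $U(\cQ')$, which gives the bound for the volume.
\end{proof}

The second half spends the gain to recover the other parameters.

\begin{lemma}\label{lem:B}\sl Let $\cC$ have range $\poly$ and type $(cN,1/\poly)$ on $\cQ$, and let $\gamma=I$ on $U(\cQ)$. Then $E_\gamma+\cC$ is equivalent to $E_{\gamma'}+\cC'$, where $\cC'$ is admissible on a region $\cQ'$ and \eqref{eq:step} holds.
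\end{lemma}

\begin{proof}
\emph{Step 1: a graph of degree three.} Use the normal form, in which now $t_\alpha\geq cNT$. List the indices of each cell by increasing $t_\alpha$, and deal them cyclically into $\poly$ groups, so many that the $j$-th index of each group has $t_\alpha\geq Nj^{1/p}$. Call two groups \emph{partners} if their cells touch or are within the range of $\cC$.

Let $g=1/N$. To each group, in a cell $Q$ say, associate a complete binary tree of depth $m=\lceil C\log N\rceil$. Reserve one leaf for each point of $\frac32Q\cap g\Z^d$, and call these leaves \emph{antennas}. For each pair of partners, join an unused leaf of one tree to an unused leaf of the other. This includes a group paired with itself. We obtain a graph of degree at most $3$. Give each node $v$ a point $x_v\in g\Z^d$: its own point if $v$ is an antenna, and any point of its cell otherwise.

\emph{Step 2: the layout.} Choose integers $1\leq c_v<\bar c\leq\poly$ which differ for distinct nodes within Euclidean distance $N^{C_1}$, with $C_1=C_1(d)$ large compared with the exponent of the range. Let $\ell=g/(10\bar c)$, $\rho=\ell/(100d)$ and $h=\rho/(100\lceil\sqrt N\rceil)$. The node $v$ has seven \emph{ports}
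\[x_v+(10c_v+i)\ell(1,\dots,1),\qquad i=0,\dots,6 .\]
For each edge of the graph we draw two paths between ports of its two nodes. Each port with $i\geq1$ is used at most once, and port $0$ is not used. If the ports have coordinates congruent to $k\ell$ and $k'\ell$ modulo $g$, we take a simple path of $\poly$ steps in $\bigcup2Q$, following a shortest chain of cells, along lines whose $d-1$ constant coordinates lie in $\{k\ell,k'\ell\}+g\Z$. Nearby paths use disjoint pairs of residues. As $d-1>d/2$, the paths are disjoint in the lattice $\ell\Z^d$ and avoid all other ports. Adding heads, we get disjoint dumbbells.

\emph{Step 3: moving the correction to the graph.} Apply Lemma \ref{lem:sampling} to $F_\alpha$, with the balls of radius $\rho$ at the ports $0$ of the antennas of its group. Again $\kappa\leq e^{-cN/\log N}$. Substitute $u-\sum y_\alpha\varphi_\alpha$ for $u$. This replaces $F_\alpha$ by $F'_\alpha+F''_\alpha$ in \eqref{eq:normal}, and adds
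\begin{equation}\label{eq:gram}
\sum_{\alpha,\beta}y_\alpha y_\beta\ip{\nabla\varphi_\alpha-2F_\alpha}{\nabla\varphi_\beta}.
\end{equation}
The terms with $F''$ are local and negligible. The new matrix $S$ couples only partners, and $|S_{\alpha\beta}|\leq e^{-(t_\alpha+t_\beta)/3}$, $\|F'_\alpha\|\leq e^{-t_\alpha/3}$.

Place the variables $\xi$ of a group at the root of its tree, and let $\mathsf D=\operatorname{diag}(e^{-t_\alpha/(6m)})$ on this group. At every other node, name $\mathsf D$ times the variable of the parent. The variable named at a leaf then stands for $\mathsf D^m\xi$. Express the block of $S$ between two partners through the variables of their joined leaves. Express the part of $F'$ on each ball through the variable of the corresponding antenna.

Let $\sigma_v$ be the hidden variable at $v$, multiplier included. Apart from $E_\gamma+\ip{J\sigma}{\sigma}$ and negligible terms, we now have one term $2\ip{M\sigma_v}{\sigma_{v'}}$ for each edge, and for each antenna $v$ one term coupling $\sigma_v$ with $\nabla u$ on its ball. All have type $(cN/m,cN/m)$, and hence type $(\sqrt N,\sqrt N)$.

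The remaining changes of variables are local and bounded by $C_N$. They keep negligible local terms negligible and local, and we do not display such terms.

\emph{Step 4: two cables for each edge.} We use the following consequence of the singular value decomposition. If $\omega_j$ decreases and $s_j(M)\leq\omega_j^2s_j(W_{12})$, then $\ip{M\sigma}{\sigma'}=W_{12}(A_1\sigma,A_2\sigma')$ for operators $A_i$ into $\cB_i$ with $s_j(A_i)\leq\omega_j$.

Let $\omega_j=\exp(-\sqrt N(T+j^{1/p})/8)$. For an edge we have $s_j(M)\leq\omega_j^4\leq\omega_j^2s_j(W_{12}^0)$, so $M$ factors through $W^0_{12}$. On the first dumbbell of the edge take a cable $W$ from Proposition \ref{prop:cables}(a), with $\epsilon=e^{-Cn}$ and $C$ large. Replacing $W^0$ by $W$ leaves a discrepancy with singular values at most $\epsilon\omega_j$. This is at most $\omega_j^{1/2}s_j(W'_{12})$, where $W'$ is the cable from Proposition \ref{prop:cables}(b) on the second dumbbell. So the discrepancy factors exactly through $W'_{12}$.

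The edge terms have thus become a sum over the dumbbells of terms
\[2W_{12}(b_1,b_2),\qquad b_1=A_1\sigma_v,\quad b_2=A_2\sigma_{v'},\]
where $W$ is a cable and $A_1,A_2$ have type $(c\sqrt N,c\sqrt N)$.

\emph{Step 5: feeding the cables.} Fix a dumbbell, with $W=\sC_{B''}$ and $b=(b_1,b_2)$. On $B'_1\cup B_2'$ write $H_{B''}u=\Pi u+\Pi_0u$, where $\Pi u$ contains the degrees greater than $k_0$. The operator $\Pi$ into $\cB_1\oplus\cB_2$ has type $(c\log N,c)$. We have
\[2W_{12}(b_1,b_2)=W(b+\Pi_0u)-W_{11}(b_1)-W_{22}(b_2)-\big[W(b+\Pi_0u)-W(b)\big].\]
The bracket has rank at most $Ck_0^p$. Its norm is at most $Ce^{-n/2}$ for both kinds of cable, since $W^0$ annihilates the degrees up to $k_0$. So it is negligible.

Write $u=H_{B''}u+w$ on $B''$. Apart from negligible terms, $w$ occurs only in $E(w)$. By \eqref{eq:reduction} and completion of the square, a bounded change of the variable $w$ turns
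\[E(w)+W(b+\Pi_0u)\qquad\text{into}\qquad E(w)+\sC(b+\Pi_0u+w).\]
For $q\in\cB_1\oplus\cB_2$, let $\Phi q\in H^1_0(B'')$ equal $q$ on the balls $B_i'$ and be harmonic on the annuli $B_i''\setminus B_i'$. On the heads, $b+\Pi_0u+w=u+\Phi(b-\Pi u)$. Take this last function as the new $u$, which is an invertible change because $\Pi\Phi=0$. The result is that $E_\gamma(u)+W(b+\Pi_0u)$ is replaced by
\begin{equation}\label{eq:feed}
E_\gamma(u)+\sC(u)-2E\big(u,\Phi(b-\Pi u)\big)+E\big(\Phi(b-\Pi u)\big).
\end{equation}
The last two terms split into one part for each end of the dumbbell. Each part involves the hidden variable of that end, and the traces of $u$ on $\partial B_i'$ and $\partial B_i''$ modulo a common constant. So it involves $\nabla u$ only on the annulus, and it has type $(c\log N,c)$.

\emph{Step 6: clearing the solids.} The solid of the dumbbell crosses both annuli, and we must move the last terms off it. Cover each annulus by $C$ cubes of side $\rho$. Their doubles avoid the heads, the balls of the antennas and the other dumbbells. As in the normal form, name the functionals of $\nabla u$ on these cubes. They then occur only in a sum $2\sum y_\alpha\ip{F_\alpha}{\nabla u}$, where $\|F_\alpha\|\leq e^{-t_\alpha}$, $t_\alpha\geq cT\log N$, and at most $Ct^p$ indices per annulus have $t_\alpha\leq t$.

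Apply Lemma \ref{lem:sampling} in each cube, rescaled, with a $Ch$-dense set of balls of radius $h$ outside the solid. This is possible because the solid has width $20h$ there, and it gives $\kappa\leq e^{-c\rho/h}\leq e^{-c\sqrt N}$. Substitute $u-\sum y_\alpha\varphi_\alpha$ for $u$, which does not affect the forms $\sC$. The new terms with $F''$ are negligible. Those with $F'$, and those of the form \eqref{eq:gram}, have type $(c\log N,c)$.

\emph{Step 7: conclusion.} We have reached a form \eqref{eq:before}. Here $\mathcal S$ consists of negligible local terms and, for each node, at most $C$ terms of type $(c\log N,c)$. The latter involve only hidden variables of that node, and $\nabla u$ outside the solids within distance $C\ell$ of its port $0$. Insert the solids, with the conductivities of the cables. The brackets in \eqref{eq:after} are negligible. Only two conductivities are needed for each shape of dumbbell, so \eqref{eq:step} holds.

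Attach the hidden variables of a node to a cell of $\cQ'$ at its port $0$. The terms of the node then have range at most $C\ell/h\leq C\sqrt N\leq N$, and each cell is reached by at most $C$ nodes.

The negligible terms have range $\poly$. Take one of their blocks $\ip{Mz_Q}{z_{Q'}}$, and a chain of $k\leq\poly$ steps from $Q$ to $Q'$. Factor $M=M_k\cdots M_1$ with $s_j(M_i)=s_j(M)^{1/k}$. Name the successive partial products, applied to $z_Q$, at the successive cells of the chain. The resulting terms have range $1$ and are still negligible, and each cell lies on at most $\poly$ chains.

The whole correction now has range $N$ and type $(c\log N,c)$. For large $N$ it is admissible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Apply Lemmas \ref{lem:A} and \ref{lem:B} alternately, with the same $N$ and $T$. We get equivalent forms $E_{\gamma_k}+\cC_k$, with $\cC_k$ admissible on $\cQ_k$. The sets $U_k=U(\cQ_k)$ decrease and $|U_k|\to0$. Each step changes the conductivity only where it was $I$. So by \eqref{eq:step} the $\gamma_k$ have common ellipticity bounds, and they stabilize almost everywhere to a conductivity $\tilde\gamma$, with $\tilde\gamma=\gamma_k$ outside $U_k$. Its restriction $\gamma^\sharp$ to $U$ does not depend on $\gamma$.

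Eliminating the hidden variables turns $E_{\gamma_k}+\cC_k$ into $E_{\tilde\gamma}+\mathsf R_k\geq\frac12E_{\gamma_k}$, where $\mathsf R_k$ acts on $U_k$ with norm bounded in $k$. Let $u$ minimize $E_{\tilde\gamma}$ with trace $f$. By the uniform coercivity, the minimum of $E_{\tilde\gamma}+\mathsf R_k$ with trace $f$ is
\[\ip{\Lambda_{\tilde\gamma}f}{f}+O\Big(\int_{U_k}|\nabla u|^2\Big).\]
This minimum is the critical value of $E_\gamma+\cC$ for every $k$. Let $k\to\infty$.
\end{proof}

\section{The range and the cloak}\label{sec:proofs}

We now prove the theorems. Constants may again depend on all the data.

\begin{proof}[Proof of Theorem \ref{th:range}]
Let $\gamma=I$ outside a compact set $K\subset D$. Condition (i) is clear. If $u$ is the solution with trace $f$, then
\[\ip{(\Lambda_\gamma-\Lambda_I)f}{f}=\int_K(\gamma-I)\nabla u\cdot\nabla u_f,\qquad\|\nabla(u-u_f)\|_{L^2(D)}\leq C\|\nabla u_f\|_{L^2(K)}.\]
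This gives (ii), with a constant depending only on the ellipticity bounds. Off the diagonal, the kernel of $\Lambda_\gamma$ is $-\partial_{\nu_x}\partial_{\nu_y}$ of the Green function, which is positive and is harmonic near $\partial D$. Hopf's lemma, applied in each variable, gives (iii).

Conversely, assume (i)--(iii). By (i) and (ii), $\ip{(\Lambda-\Lambda_I)f}{f}=\mathsf R(u_f)$ for a form $\mathsf R$ acting on $K$. We first continue $\Lambda$ to the domains $D_\tau=\{x\in D:\dist(x,\partial D)>\tau\}$.

The projections $G_\tau=G_D-G_{D_\tau}$ tend strongly to $0$ as $\tau\to0$. Their ranges consist of gradients which are harmonic near $K$, so $\|1_KG_\tau\|\to0$ by compactness. Thus $\mathsf R_\tau=\mathsf R(1-G_\tau\mathsf R)^{-1}$ is defined for small $\tau$, acts on $K$, and tends to $\mathsf R$ in norm. The computation behind \eqref{eq:reduction}, with $G_\tau$ in place of $G_\Omega$, shows that $\ip{\Lambda f}{f}$ is the critical value with trace $f$ of
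\begin{equation}\label{eq:inward}
\int_{D\setminus D_\tau}|\nabla u|^2+\cA(u|_{\partial D_\tau}),\qquad\cA(u|_{\partial D_\tau})=(E+\mathsf R_\tau)(H_{D_\tau}u).
\end{equation}
The kernel of $\cA$ is the DN kernel of the Laplacian on $D_\tau$ plus a smooth kernel, bounded uniformly in $\tau$. By \eqref{eq:douglas} it is negative in a fixed neighbourhood of the diagonal. Outside that neighbourhood it converges uniformly to the kernel of $\Lambda$, because Green functions depend smoothly on the domain. By (iii), for small $\tau$ the form $\cA$ is as in Lemma \ref{lem:rods}. We fix such a $\tau$, so small that $D_\tau$ contains the compact set on which the conductivity is prescribed.

Apply Lemma \ref{lem:rods} with $V=D_\tau$, $V^+=D_{2\tau/3}$ and $\Omega=D_{\tau/3}$, and put $\cC=m_\cA-E_\gamma^\Omega$. By \eqref{eq:inward}, the minimum of $E_\gamma+\cC$ with trace $f$ is $\ip{\Lambda f}{f}$. The layer $\Omega\setminus V^+$ is connected, so $\cC$ can be written as a form acting on it, as in \eqref{eq:collar}. By \eqref{eq:taylor},
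\[s_j(\cC)\leq C\epsilon\exp(-\lambda j^{1/p}),\]
with $C$ and $\lambda>0$ independent of $\epsilon$. Let $\cQ$ be the set of cubes of a fine grid which meet the layer, so that $U(\cQ)\subset D\setminus\overline V$. Choose an even $N\geq\max\{N_0,\#\cQ,1/\lambda\}$, then $T\geq T_0$, and then $\epsilon$ with $C\epsilon\leq e^{-T}$. Now $\cC$ is admissible, and Proposition \ref{prop:main} gives the required conductivity.

Finally, let $\partial D$ be analytic and $\Lambda$ symmetric. The Poisson kernel $P(z,\cdot)$ is analytic on $\partial D$, uniformly for $z$ near $K$. So (ii) implies (ii$'$), the kernel being $\ip{\mathsf R\nabla P(\cdot,x)}{\nabla P(\cdot,y)}$. For the converse, let $g$ be analytic on $\partial D$. The Cauchy--Kovalevskaya theorem gives $v$, harmonic near $\partial D$, with $v=0$ and $\partial_\nu v=g$ on $\partial D$. For a cut-off $\chi$ equal to $1$ near $\partial D$ we have $\int_{\partial D}fg=\int_Du_f\Delta(\chi v)$. Applying this in each variable of the analytic kernel,
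\[\ip{(\Lambda-\Lambda_I)f}{f}=\iint\psi(x,y)u_f(x)u_f(y),\qquad\psi\in C_c^\infty(D\times D).\]
The left side is unchanged when a constant is added to $f$, so Poincar\'e's inequality gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cloak}]
Let $r<R'<R$. It is enough to find a conductivity on $\{r<|x|<R'\}$ such that the DN map on $|x|=R'$ is independent of the conductivity placed in $\{|x|\leq r\}$. Indeed, we then fill it with $I$, prescribe the result on $\{|x|\leq R'\}$, and apply Theorem \ref{th:range} with $\Lambda=\Lambda_I$.

Take $r<r_1<\dots<r_6<R'$, and write $A_{ik}=\{r_i<|x|<r_k\}$. In each of the forms $E^{A_{12}}$ and $E^{A_{56}}$, expand the two boundary traces in spherical harmonics. The cross terms between the two traces decay exponentially in the degree, relative to the energy. Let $\cC$ be minus the sum of the cross terms of degree greater than $k_1$. Let $\cQ$ be the set of cubes of a fine grid which meet $A_{12}\cup A_{56}$. Fix $N\geq\#\cQ$ large, then $T$, and then $k_1$ so large that $\cC$ is admissible.

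Let $\mathcal H$ be the span of the spherical harmonics of degrees $1,\dots,k_1$, and let $X\in\mathcal H\otimes\mathcal H$ be small. On $\partial A_{34}$, let $\cA_X$ be the form of Lemma \ref{lem:rods} whose kernel is $1-X(x/r_4,y/r_3)$ for $|x|=r_4$, $|y|=r_3$, and $1$ for two points of the same sphere. Remark \ref{rem:family}, with $V=A_{34}$ and $\Omega=A_{25}$, gives a continuous family $\gamma_X$ approximating $\cA_X$.

Let $F_X(f,g)\geq0$ be the minimum of $E_{\gamma_X}+\cC$ over functions on $A_{16}$ whose outer trace is $f$ and whose inner trace is $g$ plus a free constant. It is unchanged when constants are added to $f$ or to $g$. By the choice of $\cC$, the components of $f$ and $g$ of degree greater than $k_1$ decouple. So the cross term of $F_X$ between $f$ and $g$ is an element $\Xi(X)\in\mathcal H\otimes\mathcal H$, continuous in $X$.

As the accuracy of the approximation increases, $\Xi$ converges uniformly to the smooth map $\Xi^0$ defined in the same way with $\cA_X$. The form $\cA_0$ is invariant under rotations and couples the two spheres only through their means, so $\Xi^0(0)=0$. The derivative of $\Xi^0$ at $0$ sends $X$ to a nonzero multiple of $\iint X\,v_f\otimes v_g$. Here $v_f$ is the trace on $|x|=r_4$ of the minimizer with data $(f,0)$, and $v_g$ is the trace on $|x|=r_3$ of the minimizer with data $(0,g)$, both for $X=0$. In each degree between $1$ and $k_1$ these are positive multiples of $f$ and $g$. So the derivative is invertible. By the Brouwer degree, $\Xi(X)=0$ for some $X$ if the approximation is good enough.

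For this $X$ we have $F_X(f,g)=F_X(f,0)+F_X(0,g)$. Whatever conductivity fills $\{|x|\leq r\}$, the least value of $E_{\gamma_X}+\cC$ on $\{|x|<r_6\}$ with trace $f$ is therefore $F_X(f,0)$, attained by a function which is constant on $\{|x|<r_1\}$. Proposition \ref{prop:main}, in the ball of radius $R'$, replaces $\cC$ by a conductivity which does not depend on the filling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:noise}]
Conditions (i)--(iii) are preserved by convex combinations. The kernel of $\Lambda\in\cR$ is continuous and negative off the diagonal, and tends to $-\infty$ at the diagonal by \eqref{eq:douglas}. So it is at most $-2\epsilon$ for some $\epsilon>0$. Then $\Lambda+e$ satisfies (i), (ii$'$) and (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:scalar}]
We use the following facts from \cite{Sp,MS}. A sequence of conductivities with common ellipticity bounds has a $G$-convergent subsequence. This convergence is local, and implies convergence of $\ip{\Lambda_\gamma f}{f}$ for each $f$. Every conductivity is the $G$-limit of scalar conductivities with common ellipticity bounds.

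By compactness and locality, a limit as in the statement belongs to $\cR$. Conversely, if $\Lambda$ satisfies (i)--(iii), take $\gamma$ from Theorem \ref{th:range} and scalar conductivities $\gamma_k$ which $G$-converge to it. By locality we may set $\gamma_k=1$ in a fixed neighbourhood of $\partial D$. The $\Lambda_{\gamma_k}$ then satisfy (ii) with the same $K$ and $C$, and converge weakly to $\Lambda$. Since $f\mapsto\nabla u_f|_K$ is compact, they converge in norm.
\end{proof}

\end{document}
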